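\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\V}{\mathcal V}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Ts}{\mathsf T}
\newcommand{\Xs}{\mathsf X}
\newcommand{\sss}{\mathsf s}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\hT}{\widehat T}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
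\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title{Rotational invariance of $Z$-invariant lattice models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1cm}
\begin{abstract}
A $Z$-invariant model is a spin model on rhombus tilings whose weights depend on the rhombus angles and satisfy the Yang--Baxter equation. For a general class of such models with positive weights, we prove a local formula for the two-point function, in which Kenyon's discrete exponentials are replaced by Blaschke products. We then prove that spin correlations on the square lattice are invariant under rotations at large scales, with explicit error terms. The class contains the whole critical line of the eight-vertex model, the critical ferromagnetic Ashkin--Teller models, the ADE height models and the Fateev--Zamolodchikov models. The proof uses no correlation inequality, crossing estimate or Bethe ansatz.
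\end{abstract}

\section{Introduction}

In this paper, we prove that the Yang--Baxter equation implies rotational invariance at large scales, for a general class of planar spin models. The starting point is the isoradial dimer model. Its free energy \cite{dT} and its inverse Kasteleyn matrix \cite{Kenyon} are given by local formulas in the rhombus angles, and the second formula determines the behavior of the model at large distance. These results rest on determinants. Following Baxter \cite{Baxter78}, one expects locality to hold for every $Z$-invariant model. One also expects a critical model to be isotropic when it is drawn with rhombi \cite{KP}. We prove statements of both kinds for interacting models. As an example, we show in Section \ref{sec:AT} that the spin correlation of the critical Ashkin--Teller model depends only on the distance $R$, up to a relative error $O(R^{-2}\log^3R)$. We first describe the setting.

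\subsection{Face models}\label{sec:face}

A {\bf rhombus tiling} is an edge-to-edge tiling of the plane $\CC$ by rhombi of side $1$. Its vertices are those of an isoradial graph and of its dual.

Spins take their values in a finite graph $S$, in which loops are allowed. We assume that $S$ either is a tree with at least one edge, or has a vertex adjacent to all vertices, itself included. A {\bf configuration} assigns a spin $\sigma_x\in S$ to each vertex $x$ of the tiling, in such a way that neighboring vertices have adjacent spins.

A vertex with spin $a$ has a weight $\nu(a)>0$. A rhombus with spins $a,b,c,d$ in cyclic order, and with angle $\theta$ at the vertices carrying $a$ and $c$, has a weight $W_\theta(a,b,c,d)$. We set $W_\theta(a,b,c,d)=0$ unless $a\sim b\sim c\sim d\sim a$. When the spins outside a finite region are fixed, the {\bf Boltzmann measure} gives a configuration of the region a probability proportional to the product of the weights of its vertices and rhombi.

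\subsection{$Z$-invariant models}\label{sec:Z}

Let $\Hs_n$ be the Hilbert space whose orthonormal basis consists of the paths $\ba=(a_0,\dots,a_n)$ of $S$; a path may repeat vertices. For $0<j<n$, the {\bf face operator} $X_j(u)$ changes only the spin $a_j$. When $a_{j-1}=a$ and $a_{j+1}=c$, its entry from $a_j=b$ to $a_j=d$ is
\[
\sqrt{\nu(b)\nu(d)}\;W_u(a,b,c,d).
\]
We write $X(u)$ for $X_1(u)$ acting on $\Hs_2$. In this paper, a model is called {\bf $Z$-invariant} if its weights are entire functions of $u$ of finite order, and satisfy the following conditions.
\begin{enumerate}
\item[(Z1)] {\em Positivity.} $W_u(a,b,c,d)>0$ when $0<u<\pi$ and $a\sim b\sim c\sim d\sim a$.
\item[(Z2)] {\em Symmetry.} $W_u(a,b,c,d)=W_u(a,d,c,b)=W_{\pi-u}(b,c,d,a)$.
\item[(Z3)] {\em Yang--Baxter equation.} $X(0)=\Id$, $X(u)X(-u)=\varrho(u)\Id$ for a scalar function $\varrho$, and
\[
X_1(u)X_2(u+v)X_1(v)=X_2(v)X_1(u+v)X_2(u).
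\]
\item[(Z4)] {\em Non-degeneracy.} The function $\varrho$ has no zero in some strip $|\re u|<\eps_0$. Moreover $X_1(u)\cdots X_N(u)\neq0$ for every $N$ when $0<\re u<\pi$.
\end{enumerate}
Condition (Z2) says that the weight of a rhombus is well defined and invariant under isometries. The second half of (Z4) is automatic at points where $\varrho(u)\ne0$.

Here are the main critical examples. Write $\sss(u)=\sin(\gamma u/\pi)/\sin\gamma$.
\begin{itemize}
\item The ADE models \cite{Pasquier}, which include the critical models of \cite{ABF} and the critical $3$-state Potts model. Here $S$ is a Dynkin diagram with Perron eigenvalue $2\cos\gamma$ and Perron eigenvector $\nu$, and $W_u=\sss(\pi-u)\delta_{bd}/\nu(b)+\sss(u)\delta_{ac}/\nu(a)$.
\item The critical eight-vertex model in its spin form \cite[Chapter 10]{BaxterBook}. Here $S=\{\pm1\}$, all spins are adjacent, $\nu=1$, $0<\gamma<\pi$, and
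\[
W_u(a,b,c,d)=\frac{h_{ac}(\pi-u)\,h_{bd}(u)}{h_{abcd}(\pi)},\qquad h_{1}(u)=\cos\frac{\gamma u}{2\pi},\quad h_{-1}(u)=\sin\frac{\gamma u}{2\pi}.
\]
The second half of (Z4) holds because constant configurations have nonzero weight.
\item The Ashkin--Teller model, see Section \ref{sec:AT}, and the $\ZZ_N$ models of \cite{FZ}. For these, $S$ is a star whose leaves are the physical spin values.
\end{itemize}

\subsection{Cylindrical measures}\label{sec:cyl}

For $\bal\in(0,\pi)^\ZZ$, the {\bf layered tiling} $G_{\bal}$ consists of horizontal rows of rhombi, the rhombi of row $n$ having sides $1$ and $e^{i\alpha_n}$. When all angles equal $\theta$, we get the rhombic lattice $G_\theta=\ZZ+e^{i\theta}\ZZ$. In particular $G_{\pi/2}=\ZZ^2$. The {\bf parity} of the vertex $m+ne^{i\theta}$ is that of $m+n$.

For two paths $\sigma,\sigma'$ with $N$ steps, the weight of the row lying above $\sigma$ and below $\sigma'$ is
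\[
T^\circ_N(u)(\sigma',\sigma)=\prod_{j=1}^N\sqrt{\nu(\sigma_j)\nu(\sigma'_{j-1})}\;W_u(\sigma_{j-1},\sigma_j,\sigma'_j,\sigma'_{j-1}).
\]
Let $M$ be even. The {\bf transfer matrix} $T_M(u)$ is the restriction of $T^\circ_M(u)$ to closed paths. As recalled in Section \ref{sec:proof1}, these matrices commute, and share a positive unit eigenvector $\Psi$ with eigenvalue $\Lambda_M(u)$. Set $\hT(u)=T_M(u)/\Lambda_M(u)$. The {\bf cylindrical measure} on $G_{\bal}/M\ZZ$ gives to the configurations $\sigma^k,\dots,\sigma^n$ of consecutive horizontal lines the probability
\begin{equation}\label{eq:cyl}
\Psi(\sigma^k)\Psi(\sigma^n)\prod_{j=k+1}^n\hT(\alpha_j)(\sigma^j,\sigma^{j-1}).
\end{equation}
For $\ZZ^2$, it is the limit of the Boltzmann measures on tori of width $M$ and large even height.

We show in Section \ref{sec:eigen} that every sequence of even integers $M\to\infty$ has a subsequence along which these measures converge for all $\bal$. We fix any such subsequence, and denote the limits by $\PP_{\bal}$. They are Gibbs measures. We write $\PP_\theta$ for the measure on $G_\theta$, and $\EE$ for the expectation on $\ZZ^2$.

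\subsection{Results}\label{sec:results}

Let $\HH$ be the upper half-plane. Given $\eps>0$, let $\B$ be the set consisting of the zero function and of the holomorphic functions $B$ on $\HH$ such that:
\begin{itemize}
\item $|B|\le1$ and $B(-\bar w)=\overline{B(w)}$;
\item $B$ extends continuously to $\RR\setminus\{0\}$, where it has modulus $1$;
\item all zeros of $B$ lie in the sector $\eps\le\arg w\le\pi-\eps$.
\end{itemize}

\begin{thm}[Local formula]\label{thm1}
Consider a $Z$-invariant model. There is $\eps>0$ such that the following holds.
\begin{enumerate}
\item For every $f:S\to[-1,1]$, there is a positive measure $\mu_f$ on $\B$, of mass at most $1$ and invariant under the dilations $B\mapsto B(t\,\cdot)$, $t>0$, such that for every layered tiling $G_{\bal}$ and all vertices $x,y$,
\begin{equation}\label{eq:local}
\EE_{\bal}[f(\sigma_x)f(\sigma_y)]=\int_\B\;\prod_{j=1}^nB(\zeta e_j)\;d\mu_f(B).
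\end{equation}
Here $e_1,\dots,e_n$ are the steps of a shortest path from $x$ to $y$, and $\zeta$ is any complex number such that all $\zeta e_j$ lie in $\HH$.
\item For $0<\varphi<\pi$, the rotation by $\varphi$ maps $\PP_{\pi-\varphi}$ to $\PP_\varphi$.
\end{enumerate}
\end{thm}

To state rotational invariance, we need two normalizations. The first one is
\[
\Gamma_f(R)=\int_\B|B(i)|^R\,d\mu_f(B),\qquad R>0.
\]
By (\ref{eq:local}), it interpolates the correlation at even distances along an axis of $\ZZ^2$. The second one, $\Theta_f(R)$, is the maximum over boundary conditions of the absolute value of the Boltzmann expectation of $f(\sigma_0)$ in the box $[-R,R]^2\cap\ZZ^2$.

\begin{thm}[Rotational invariance]\label{thm2}
Consider a $Z$-invariant model on $\ZZ^2$, and functions $f,f_1,\dots,f_k:S\to[-1,1]$.
\begin{enumerate}
\item There is a constant $C$ such that, for every even vertex $x$ with $R=|x|\ge C$ and $\Gamma_f(R)\ge R\exp(-R^{2/3})$,
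\[
\left|\frac{\EE[f(\sigma_0)f(\sigma_x)]}{\Gamma_f(R)}-1\right|\le\frac{C}{R^2}\,\log^3\frac{R}{\Gamma_f(R)}.
\]
\item Let $0<\varphi<\pi$ and $z_1,\dots,z_k\in\CC$. Suppose that the numbers $\im z_j$ are distinct, and that so are the numbers $\im(e^{i\varphi}z_j)$. There are $c,C>0$ such that the following holds for $R\ge C$. If, for each $j$, the vertices $x_j$ and $y_j$ have the same parity and are within distance $2$ of $Rz_j$ and $Re^{i\varphi}z_j$ respectively, then
\[
\Bigl|\,\EE\prod_{j=1}^kf_j(\sigma_{x_j})-\EE\prod_{j=1}^kf_j(\sigma_{y_j})\Bigr|\le\frac CR\prod_{j=1}^k\Theta_{f_j}(cR)+Ce^{-cR}.
\]
\end{enumerate}
\end{thm}

\begin{itemize}
\item For $B(w)=(w-it)/(w+it)$, the product in (\ref{eq:local}) is a discrete exponential of the kind used in \cite{Kenyon}. In general, almost every nonzero $B$ is a Blaschke product (Section \ref{sec:B}). The measure $\mu_f$ does not depend on the tiling, but we do not compute it.

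\item At a critical point, $\Gamma_f$ and $\Theta_f$ are expected to be powers of $R$ for a suitably centered $f$, and $\Theta_f$ is the usual normalization of the spin field. The second part of Theorem \ref{thm2} then says that every continuous subsequential scaling limit of the correlations is rotation invariant. The power $R^{-2}$ of the first part is the true order of the anisotropy in the critical Ising model. Theorem \ref{thm2} also holds for off-critical models, but gives no isotropy for correlations which decay exponentially.

\item For spin correlations of the Ising model, rotational invariance and universality on isoradial graphs are known through discrete holomorphicity, see \cite{CIM}. Near the Ising point, energy correlations of the eight-vertex and Ashkin--Teller models have been treated by renormalization \cite{Mastropietro}. The closest work is that of Duminil-Copin, Kozlowski, Krachun, Manolescu and Oulamara \cite{DKKMO}. They prove rotational invariance of the critical random-cluster model with $1\le q\le4$, with consequences for the Potts models and for the six-vertex model with $\sqrt3\le c\le2$. Their proof uses positive association, crossing estimates and the Bethe ansatz analysis of \cite{DKKMT}. Their result concerns interfaces, which we do not consider. We know of no earlier proof for spin correlations along the whole eight-vertex or Ashkin--Teller lines, or for the $\ZZ_N$ models with $N\ge5$.

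\item We do not prove the existence of scaling limits, nor their scale invariance. Nor do we prove a lower bound on $\Gamma_f$ for all critical models. For the example below, such a bound is easy to obtain.
\end{itemize}

\subsection{Example: the Ashkin--Teller model}\label{sec:AT}

This model has two spins $\tau_x,\tau'_x\in\{\pm1\}$ at each even vertex of $\ZZ^2$. Two diagonal neighbors $x,y$ contribute the weight $\exp(J\tau_x\tau_y+J\tau'_x\tau'_y+U\tau_x\tau_y\tau'_x\tau'_y)$.

\begin{cor}\label{cor}
Suppose that $\sinh2J=e^{-2U}$ and $0\le U\le J$. For every limit of cylindrical measures, there is a positive function $\Gamma$ such that, as the even vertex $x$ tends to infinity,
\[
\langle\tau_0\tau_x\rangle=\Gamma(|x|)\left(1+O\Bigl(\frac{\log^3|x|}{|x|^2}\Bigr)\right).
\]
\end{cor}

\begin{proof}
Let $S$ be the star with center $*$ and leaves $\{\pm1\}^2$. Take $\nu(*)=2$, and $\nu=1$ on the leaves. On paths with $a_j=*$, let $P_j$ be multiplication by $\tau_{j-1}\tau_{j+1}$. On the other paths, let $P_j$ flip $\tau_j$. Define $P'_j$ in the same way from $\tau'$. For $0\le\gamma\le\pi/2$, with $\sss(u)=u/\pi$ if $\gamma=0$, set
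\[
2X_j(u)=1+\sss(\pi-u)+\sss(u)(P_j+P'_j)+(1-\sss(\pi-u))P_jP'_j.
\]
The involutions $P_1,P'_1,P_2,P'_2$ have the same commutation relations as the products of Pauli matrices $\sigma_1^x\sigma_2^x$, $\sigma_1^y\sigma_2^y$, $\sigma_2^y\sigma_3^y$, $\sigma_2^x\sigma_3^x$, and these relations define a simple algebra. So (Z3) follows from the Yang--Baxter equation of the six-vertex model, with $\varrho(u)=\sss(\pi-u)\sss(\pi+u)$. The other conditions are read off the formula.

Let $s=\sss(\pi/2)\in[1/2,1/\sqrt2]$. On $\ZZ^2$, a pair of diagonal neighbors has weight proportional to $1+s$, $s$ or $1-s$, when respectively two, one or none of its spins agree. As $\gamma$ varies, these are the couplings of the statement. The physical spins occupy each sublattice with probability $1/2$. Taking $f=\tau$ and $f(*)=0$, we thus have $\langle\tau_0\tau_x\rangle=2\EE[f(\sigma_0)f(\sigma_x)]$.

It remains to bound $\Gamma_f$ from below, by a standard duality argument. Write the weight of a pair as $(1-s)+(2s-1)(\delta+\delta')+2(1-s)\delta\delta'$, where $\delta,\delta'$ indicate agreement of $\tau,\tau'$. Expanding on a torus gives the representation of \cite{PV}. It is a random pair of edge sets $\eta,\eta'$ such that $\langle\tau_x\tau_y\rangle$ is the probability that $\eta$ connects $x$ to $y$. By Euler's formula, its law is, up to bounded factors, proportional to
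\[
\sqrt2^{\;k(\eta)+k(\eta^*)+k(\eta')+k(\eta'^*)}\left(\frac{2s-1}{\sqrt2(1-s)}\right)^{|\eta\triangle\eta'|},
\]
where $k$ counts clusters. This expression is invariant under duality. A box of side $n$ is crossed either by $\eta$ in one direction or by $\eta^*$ in the other, so it is crossed by $\eta$ with probability bounded below. Hence $\langle\tau_0\tau_x\rangle\ge cn^{-2}$ for some $x$ with $cn\le|x|\le Cn$.

By (\ref{eq:local}) and Lemma \ref{lem:B} below, $\EE[f(\sigma_0)f(\sigma_x)]\le\Gamma_f(|x|/8)+e^{-|x|/8}$. Since $\Gamma_f$ is nonincreasing, $\Gamma_f(R)\ge c'R^{-2}$ for large $R$, and Theorem \ref{thm2} applies.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:proof1}

Throughout this section, $\Sigma$ is the strip $0<\re u<\pi$. The matrices $X_j(u)$ are symmetric, and $X_j(u)^*=X_j(\bar u)$. In particular, for real $t$, we have $\varrho(it)>0$ and $X(it)/\sqrt{\varrho(it)}$ is unitary.

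Here is the idea of the proof. We cut the cylinder along a short path, and study its partition function as a matrix indexed by the spins on the two sides of the cut. We then rotate the path by a complex angle, while the cylinder stays horizontal. As $M\to\infty$, the matrix is a bounded holomorphic function of the angle in $\Sigma$, and it is Hermitian on both boundary lines. It is therefore constant. The interpretation of imaginary rotations as Lorentz boosts of the lattice is due to Tetel'man \cite{Tetelman} and Thacker \cite{Thacker}.

Section \ref{sec:row} contains the expansion on which all the estimates rest. Sections \ref{sec:free} and \ref{sec:eigen} control the normalization $\Lambda_M$ and the other eigenvalues in the whole strip. Section \ref{sec:slit} carries out the above idea, and Section \ref{sec:end1} concludes.

We first record a consequence of the assumption on $S$. There are an edge $pq$ of $S$ and a {\bf folding map} $\mathsf F:S\to S$ which preserves adjacency, satisfies $\mathsf F(a)\sim a$, and has an iterate $\mathsf F^{r}$ with image $\{p,q\}$. For a tree, $\mathsf F$ is a step towards a fixed edge $pq$, whose ends it exchanges. In the other case, $\mathsf F$ is constant and $p=q$. A configuration which alternates between $p$ and $q$ is called {\bf flat}. Consider a nonnegative matrix indexed by closed paths of even length, whose entry is positive exactly when the two paths are pointwise adjacent. It is irreducible, since iterating $\mathsf F$ leads from any path to the flat ones. This applies to $T_M(u)$ for $0<u<\pi$.

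\subsection{Adding a row}\label{sec:row}

Let $\A_{k,l}$ be the space of matrices $A(\ba,\bb)$, indexed by paths with $k$ and $l$ steps, which vanish unless $\ba$ and $\bb$ have the same first vertex and the same last vertex. We give it the trace norm $\|\cdot\|_1$. Define $\iota:\A_{k,l}\to\A_{k+1,l+1}$ and $\tr:\A_{k+1,l+1}\to\A_{k,l}$ by
\[
(\iota A)(\ba s,\bb s)=A(\ba,\bb),\qquad(\tr A)(\ba,\bb)=\sum_sA(s\ba,s\bb),
\]
where $\ba,\bb$ have the same endpoints, and juxtaposition adds the vertex $s$ to a path. The map $\iota$ repeats each block at most $|S|$ times, so its norm is at most $|S|$. The map $\tr$ adds diagonal blocks, so its norm is at most $1$. For $k=l$, both preserve positive semidefiniteness, and $\tr$ preserves the trace.

Write $\Ad_j(u)A=X_j(u)AX_j(u)^{-1}$. Since $X(0)=\Id$, there is $C_0\ge1$ such that
\begin{equation}\label{eq:Ad}
\|\Ad_j(u)-\mathrm{id}\|\le C_0|u|\qquad\text{for }|u|\le1/C_0,
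\end{equation}
whether matrices are given the trace norm or the operator norm.

Let $\Xs_N(u)=X_1(u)\cdots X_N(u)$, acting on $\Hs_{N+1}$. Then
\begin{equation}\label{eq:row}
T_N^\circ(u)(\sigma',\sigma)=\Xs_N(u)(\sigma_0\sigma',\,\sigma\sigma'_N).
\end{equation}
Fixing the four corner spins thus cuts $T^\circ_N(u)$ and $\Xs_N(u)$ into the same {\bf blocks}. Their operator norms agree up to a factor $|S|^4$.

Now fix integers $N\ge1$, $N'\ge0$ and a real number $\beta$. Let $\V_n=\A_{n+N,n+N'}$, and define $\Ts_u:\V_n\to\V_{n+1}$ by
\[
\Ts_uA=X_{n+1}(u)\cdots X_{n+N}(u)\;(\iota A)\;X_{n+N'}(2\beta-u)\cdots X_{n+1}(2\beta-u).
\]
This map adds a row of $N+N'$ faces. The first $n$ steps of the two indices record the spins on the two sides of the previous rows, and $\Ts_u$ does not change them. So, on $\V_n$, it commutes with $\Ad_j$ for $j<n$, and with $\tr$ if $n\ge1$. Its norm is bounded independently of $n$. Set $\Phi_u=\tr\circ\Ts_u$ on $\V_0$. When $N'=0$, the space $\V_0$ consists of the functions of closed paths, and $\Phi_u=T_N(u)$.

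\begin{lem}\label{lem:exchange}
If $\varrho(u-v)\ne0$, then $\Ts_u\Ts_v=\Ad_{n+1}(v-u)\,\Ts_v\Ts_u$ on $\V_n$. The maps $\Phi_u$ commute with one another.
\end{lem}

\begin{proof}
This is Baxter's argument. After shifting indices, we may take $n=0$. Let $D_N(u,v)$ be the product of the operators $X_{j+1}(u)X_j(v)$, for $j=1,\dots,N$ from left to right. Then
\[
\Ts_u\Ts_vA=D_N(u,v)\,(\iota^2A)\,D_{N'}(2\beta-u,2\beta-v)^t.
\]
Using the Yang--Baxter equation $N$ times gives $X_1(u-v)D_N(u,v)=D_N(v,u)X_{N+1}(u-v)$. Apply this relation on the left and its transpose on the right. Since $X_{N+1}(u-v)(\iota^2A)X_{N'+1}(v-u)=\varrho(u-v)\iota^2A$, we obtain
\[
X_1(u-v)\,(\Ts_u\Ts_vA)\,X_1(v-u)=\varrho(u-v)\,\Ts_v\Ts_uA,
\]
which is the first claim. The second follows from $\tr^2\circ\Ad_1=\tr^2$, and from continuity at the zeros of $\varrho$.
\end{proof}

Since $T_M(u)^*=T_M(\pi-\bar u)$, the transfer matrices are normal. They have a common orthonormal basis of eigenvectors. Their eigenvalues are entire functions satisfying $\lambda(\pi-\bar u)=\overline{\lambda(u)}$. The Perron eigenvalue of $T_M(\pi/2)$ is simple, so its eigenvector $\Psi$ is a common eigenvector, and is invariant under translations and reflections of the circle.

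The next lemma expresses a row of angle $u$ in terms of rows of a nearby angle $u_0$. The point is that its radius of convergence does not depend on the length of the rows.

\begin{lem}\label{lem:key}
Let $\xi\in\V_0$ satisfy $\Phi_u\xi=\lambda(u)\xi$ for all $u$, and let $\lambda(u_0)\ne0$. Suppose that there is $K\ge1$ such that, for every $A\in\V_1$,
\[
\|\Ts_{u_0}^lA\|_1=O\bigl(K^l|\lambda(u_0)|^l\bigr)\qquad\text{as }l\to\infty.
\]
Let $|u-u_0|\le1/(2C_0K)$, and set $\Delta=\tr\circ(\Ad_1(u_0-u)-\mathrm{id})$. Then, for every product $Y$ of maps $\Ts_v$,
\begin{equation}\label{eq:key}
Y\Ts_u\xi=\lambda(u)\sum_{l\ge0}\lambda(u_0)^{-l-1}\,\Delta^l\,Y\Ts_{u_0}^{l+1}\xi.
\end{equation}
In particular, $\lambda(u)\ne0$ if $\Ts_u\xi\ne0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:exchange},
\begin{align*}
\lambda(u_0)\,Y\Ts_u\xi=\tr Y\Ts_u\Ts_{u_0}\xi&=\tr\Ad_1(u_0-u)\,Y\Ts_{u_0}\Ts_u\xi\\
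&=\lambda(u)\,Y\Ts_{u_0}\xi+\Delta\,Y\Ts_{u_0}\Ts_u\xi.
\end{align*}
Apply the same identity to the last term, with $Y\Ts_{u_0}$ in place of $Y$, and iterate. After $l$ steps, the remainder is $\lambda(u_0)^{-l}\Delta^lY\Ts_{u_0}^l\Ts_u\xi$. Since $\|\Delta\|\le1/(2K)$ by (\ref{eq:Ad}), its norm is $O(2^{-l})$.
\end{proof}

\subsection{Norm of a row}\label{sec:free}

Let $0<u<\pi$. Consider the partition function of an $N\times n$ parallelogram of $G_u$ with free boundary spins, a rhombus being weighted by the corresponding entry of $X(u)$. It is submultiplicative in each variable. Its logarithm divided by $Nn$ therefore tends to a limit $\psi(u)$, the {\bf free energy}. By (Z1) and (Z2), $\psi$ is continuous and $\psi(\pi-u)=\psi(u)$.

Flat boundary conditions give the same limit. Indeed, a configuration can be extended outside the parallelogram by putting $\mathsf F^d(\sigma_x)$ at a vertex whose nearest point in the parallelogram is $x$, at graph distance $d$. The extension is flat at distance $r$ or more. With a frame of widths $r$ and $r+1$ on opposite sides, either flat boundary condition can be reached.

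We need the analyticity of $\psi$ in order to bound rows with a complex angle. This analyticity is the usual assumption of the inversion relation method \cite{Stroganov,Baxter82}.

\begin{prop}\label{prop:norm}
The function $\psi$ extends holomorphically to $\Sigma$. Its real part $g$ is continuous on $\overline\Sigma$, with $g(it)=g(\pi+it)=\frac12\log\varrho(it)$. There is a constant $C$ such that
\begin{equation}\label{eq:norm}
\|T^\circ_N(u)\|\le Ce^{Ng(u)}\qquad\text{for all }N\text{ and all }u\in\overline\Sigma.
\end{equation}
\end{prop}

\begin{proof}
We use Section \ref{sec:row} with $N'=N$ and $0<\beta<\pi$. We suppose at first that $2\beta$ is not a sum of two zeros of $\varrho$, which excludes countably many values.

\medskip\noindent{\em Step 1: a positive definite eigenvector.} A pair of paths with the same endpoints is a closed path of length $2N$. In this basis, the entries of $\Phi_u$ are the products $T_N^\circ(u)(\ba',\ba)\,T_N^\circ(2\beta-u)(\bb',\bb)$. Hence $\Phi_\beta$ is nonnegative and irreducible. Its Perron eigenvector $\Omega\in\A_{N,N}$ is an eigenvector of every $\Phi_u$, with an eigenvalue $\lambda_N(u)$ which is entire in $u$.

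When $\re u=\beta$, we have $2\beta-u=\bar u$. Then $\Ts_u$ preserves positive semidefiniteness, and
\begin{equation}\label{eq:kraus}
\Phi_uA=\sum_DD(u)AD(u)^*,
\end{equation}
where $D(u)$ runs over the blocks of $T_N^\circ(u)$. Since $\Omega$ is a positive multiple of the Ces\`aro limit of $\lambda_N(\beta)^{-n}\Phi_\beta^n\Id$, it is positive semidefinite.

By (\ref{eq:kraus}), each $D(u)$ preserves the range of $\Omega$ when $\re u=\beta$. By analyticity, this holds for all $u$, and in particular for $u=0$. A block $D(0)$ tests the first two spins and the last spin of a path, deletes the first spin, and appends a prescribed one. A suitable product of $N$ such blocks sends a given nonzero vector to a nonzero multiple of a basis vector. Further blocks lead to every basis vector, because $S$ is connected. So $\Omega$ is positive definite.

\medskip\noindent{\em Step 2: a strip without zeros.} Let $\re u_0=\beta$. Then
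\begin{equation}\label{eq:trace}
\lambda_N(u_0)\Tr\Omega=\Tr\bigl[\Xs_N(u_0)(\iota\Omega)\Xs_N(u_0)^*\bigr],
\end{equation}
which is positive by (Z4). If $A\in\V_1$ is positive semidefinite, then $\tr A$ is dominated by a multiple of $\Omega$, so that
\[
\|\Ts_{u_0}^lA\|_1=\Tr\Phi_{u_0}^l(\tr A)=O(\lambda_N(u_0)^l).
\]
Such matrices span $\V_1$. Lemma \ref{lem:key} thus applies with $K=1$.

If $u$ and $2\beta-u$ are in $\Sigma$, then $\Ts_u\Omega=\Xs_N(u)(\iota\Omega)\Xs_N(2\beta-u)^t$ is not zero. Indeed $\iota\Omega$ is invertible, one of the two other factors is invertible by the choice of $\beta$, and the remaining one is nonzero by (Z4). Therefore $\lambda_N(\beta+z)$ has no zero in the strip
\[
|\re z|<\min\{1/(2C_0),\,\beta,\,\pi-\beta\}.
\]

\medskip\noindent{\em Step 3: harmonicity.} In this strip, consider the holomorphic functions $\frac1N\log\lambda_N(\beta+z)$, chosen real at $z=0$. Their real parts are at most $\log(|S|\,\|X(\beta+z)\|\,\|X(\beta-z)\|)$. For real $z$, the number $\lambda_N(\beta+z)$ is the Perron eigenvalue of $\Phi_{\beta+z}$, since $\Omega$ has positive entries. The sum of the entries of $\Phi^n_{\beta+z}$ lies between the product of the flat partition functions at angles $\beta\pm z$ and the product of the free ones. By Vitali's theorem, our functions thus converge in the strip to a holomorphic function $F_\beta$ with
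\begin{equation}\label{eq:wave}
F_\beta(z)=\psi(\beta+z)+\psi(\beta-z)\qquad\text{for real }z.
\end{equation}
By the Borel--Carath\'eodory inequality, $F_\beta(z)$ is locally bounded in $(\beta,z)$. Since $\psi$ is continuous, a second use of Vitali's theorem extends $F_\beta(z)$ to all $\beta\in(0,\pi)$, continuously in $(\beta,z)$.

Let $\chi$ be a smooth function with compact support in $(0,\pi)$. The function
\[
z\mapsto\int\bigl(\chi''(\beta)F_\beta(z)-\chi(\beta)F_\beta''(z)\bigr)\,d\beta
\]
is holomorphic near the imaginary axis. It vanishes for small real $z$ by (\ref{eq:wave}), hence identically. This says that the real function $g(\beta+it)=\frac12F_\beta(it)$ is weakly harmonic in $\Sigma$, so it is harmonic. It is even in $t$ and equals $\psi$ on the real axis. It is thus the real part of a holomorphic extension of $\psi$, and $g(\pi-u)=g(u)$.

\medskip\noindent{\em Step 4: the bound.} We have $\Tr\Omega\le\Tr\iota\Omega\le|S|\Tr\Omega$. Bounding the singular values of $\Xs_N$ in (\ref{eq:trace}) by those of $X$, and then using continuity in $\beta$, we get
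\begin{equation}\label{eq:g}
\log\frac{|\varrho(u)|}{\|X(-u)\|}\le g(u)\le\log\|X(u)\|
\end{equation}
at every $u\in\Sigma$ with $\varrho(u)\ne0$. Both bounds equal $\frac12\log\varrho(u)$ on the imaginary axis, which gives the boundary values of $g$.

The function $\log\|T_N^\circ(u)\|-Ng(u)$ is subharmonic in $\Sigma$. On the line $\re u=0$ it is at most $4\log|S|$, because $e^{-Ng}\Xs_N$ is unitary there. On the line $\re u=\pi$ it is also bounded by a constant, because $T_N^\circ(\pi-u)$ and $T_N^\circ(u)^t$ differ only by factors $\nu^{\pm1/2}$ at the four corners. Since $\varrho$ has finite order, Hadamard's minimum modulus theorem gives a constant $C'$ and arbitrarily large circles on which $|\varrho(u)|\ge\exp(-|u|^{C'})$. By (\ref{eq:g}), our function grows at most polynomially along these circles. The Phragm\'en--Lindel\"of principle for the strip gives (\ref{eq:norm}).
\end{proof}

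\subsection{Eigenvalues of the transfer matrix}\label{sec:eigen}

From now on we take $N=M$ and $N'=0$. Near $u=0$, the next identity is classical; it is the reason why the conserved charges are local \cite{Luscher}. We extend it along the imaginary axis. Fix $\eps>0$ with $3\eps<\min\{\eps_0,\,1/(4C_0|S|)\}$.

\begin{lem}\label{lem:inv}
Uniformly over the eigenvalues $\lambda$ of $T_M$, and uniformly on compact subsets of the strip $|\re u|\le\eps$,
\[
\lambda(u)\,\overline{\lambda(-\bar u)}\,/\,\varrho(u)^M\longrightarrow1\qquad\text{as }M\to\infty.
\]
\end{lem}

\begin{proof}
Let $|u|\le2\eps$. For $a\sim s\sim b$, let $I^s_{ba}$ be the operator on $\Hs_{M+1}$ which changes the first vertex of a path from $a$ to $b$ when the second vertex is $s$, and kills the other paths. By (\ref{eq:row}) and (Z3), for closed paths $\sigma,\tau$,
\begin{equation}\label{eq:inv}
\varrho(u)^{-M}\bigl(T_M(-u)^tT_M(u)\bigr)(\tau,\sigma)=\sum_{s\sim\sigma_0,\,\tau_0}\bigl(\Xs_M(u)^{-1}I^s_{\tau_0\sigma_0}\Xs_M(u)\bigr)(\tau s,\sigma s).
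\end{equation}
Put $A_0=I^s_{ba}$ and $A_j=\Ad_j(-u)A_{j-1}$, so that the operator on the right is $A_M$. The operator $A_j$ involves only the vertices of index at most $j+1$, and does not change the last of them. So it commutes with $X_{j+2}$, and
\[
A_j-A_{j-1}=(\Ad_j(-u)-\mathrm{id})(A_{j-1}-A_{j-2}),\qquad j\ge2.
\]
By (\ref{eq:Ad}), $\|A_M-A_{M-1}\|\le(C_0|u|)^M\le6^{-M}$.

Replace $A_M$ by $A_{M-1}$ in (\ref{eq:inv}). Only terms with $\tau_M=\sigma_M$, that is $\tau_0=\sigma_0$, remain. The appended vertex $s$ no longer affects the entries. The sum $\sum_sI^s_{aa}$ is the projection onto paths starting at $a$, and commutes with the $X_j$. The right side therefore becomes the identity matrix, and we have changed it by at most $|S|^36^{-M}$ in operator norm. Since $T_M(-u)^t=T_M(-\bar u)^*$, the ratio $h(u)$ of the statement is exponentially close to $1$ for $|u|\le2\eps$.

We now show by induction on $|k|$ that, for each integer $k$, the ratio $h$ is exponentially close to $1$ on the disc of center $ik\eps$ and radius $2\eps$. Suppose that this holds for $k$, and let $u_0=i(k\pm1)\eps$. For large $M$,
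\[
\|\Ts_{u_0}\|\le|S|\,\varrho(u_0)^{M/2}\le2|S|\,|\lambda(u_0)|.
\]
Apply Lemma \ref{lem:key} with $K=2|S|$. For $|u-u_0|\le3\eps$, the map $\Ts_u$ is injective since $\varrho(u)\ne0$, so $\lambda(u)\neq0$. The function $\frac1M\log h$ is thus holomorphic in the disc of center $u_0$ and radius $3\eps$. Its real part is bounded above independently of $M$, and the function is exponentially small on the concentric disc of radius $\eps$. By the Borel--Carath\'eodory inequality and the three circles theorem, it is exponentially small on the disc of radius $2\eps$.
\end{proof}

We shall use the following consequence of the Poisson formula in a half-disc of radius $\eps$.
\begin{enumerate}
\item[(H)] Let $h$ be harmonic in the half-disc, continuous on its closure, and at least $-\delta$. Suppose that $h\le\delta$ on the diameter, and at the midpoint of the radius perpendicular to it. Then $|h|\le C\delta$ on the concentric half-disc of radius $\eps/2$, for an absolute constant $C$.
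\end{enumerate}
Indeed, $h+\delta$ is nonnegative, and the harmonic measure on the arc seen from a point of the small half-disc is at most a constant times the one seen from the midpoint.

In the physics literature, the form of the eigenvalue ratios is derived from the inversion relation under analyticity assumptions, see \cite{KSZ}. The statement we need is the following.

\begin{prop}\label{prop:eigen}
As $M\to\infty$ through even integers, the following holds.
\begin{enumerate}
\item $\Lambda_Me^{-M\psi}\to1$ locally uniformly in $\Sigma$, and $|\Lambda_M|e^{-Mg}\to1$ locally uniformly in $\overline\Sigma$.
\item Let $\lambda_M$ be any eigenvalues of $T_M$. Along a subsequence, $\lambda_M(u)/\Lambda_M(u)$ converges locally uniformly in $\Sigma$ to $B(e^{iu})$, for some $B\in\B$. If $B\not\equiv0$, the convergence is locally uniform in $\overline\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
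For any eigenvalue, $\log|\lambda|-Mg$ is subharmonic, and bounded above on $\overline\Sigma$ by (\ref{eq:norm}). By Lemma \ref{lem:inv} and the symmetry $u\mapsto\pi-\bar u$, it tends to $0$ locally uniformly on both boundary lines. Bounding it by a Poisson integral, we find that on compact subsets of $\overline\Sigma$, uniformly in $\lambda$,
\begin{equation}\label{eq:upper}
|\lambda(u)|\le(1+o(1))\,e^{Mg(u)}.
\end{equation}

At $u=\pi/2$, the transfer matrices are symmetric, and computing the partition function of a torus in two ways gives $\Tr T_M^L=\Tr T_L^M\ge\Lambda_L^M$ for even $L$. Comparison with flat and free boundary conditions shows that $\frac1L\log\Lambda_L\to\psi$. Letting $L\to\infty$, we get $\Lambda_M(\pi/2)\ge e^{M\psi(\pi/2)}$. With (\ref{eq:upper}) and the maximum principle, this shows that every subsequential limit of $\Lambda_Me^{-M\psi}$ in $\Sigma$ equals $1$. By Lemma \ref{lem:inv}, the function $Mg-\log|\Lambda_M|$ is harmonic, for large $M$, in a given half-disc of radius $\eps$ centered on $\partial\Sigma$. Applying (H) with $\delta\to0$ completes the first part.

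Let $r_M=\lambda_M/\Lambda_M$. By (\ref{eq:upper}) and Montel's theorem, a subsequence converges in $\Sigma$ to a function $r$ with $|r|\le1$ and $r(\pi-\bar u)=\overline{r(u)}$. Suppose that $r\not\equiv0$. By Lemma \ref{lem:inv} and Hurwitz's theorem, $r$ has no zero with $0<\re u<\eps$. By (H), the functions $\log|r_M|$ are bounded on the right half of each disc of radius $\eps/2$ centered on the imaginary axis. They are also bounded on the left half, since $|r_M(u)r_M(-\bar u)|\to1$. So $r_M$ converges in these discs, and the limit has modulus $1$ on the axis. The line $\re u=\pi$ follows by symmetry. Finally, $u\mapsto e^{iu}$ maps $\Sigma$ conformally onto $\HH$.
\end{proof}

By (\ref{eq:cyl}), the probability of a finite pattern on the cylinder has the form $\langle\Psi,\Pi_n\hT(\alpha_n)\cdots\hT(\alpha_{k+1})\Pi_k\Psi\rangle$, where the $\Pi_j$ are diagonal projections. By Proposition \ref{prop:eigen} and (\ref{eq:upper}), it is a holomorphic function of the angles, bounded on compact sets as $M\to\infty$. Montel's theorem gives the subsequences announced in Section \ref{sec:cyl}. It also shows that $\PP_\theta$ depends continuously on $\theta$.

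\subsection{Slit matrices}\label{sec:slit}

For $A\in\V_n$, define $\ell A\in\A_{n,n}$ by $(\ell A)(\ba,\bb)=\sum_\sigma\Psi(\sigma)A(\ba\sigma,\bb)$. The sum is over closed paths $\sigma$ of length $M$ based at $a_n$, and $\ba\sigma$ is the concatenated path. The map $\ell$ is left multiplication by a contraction, and commutes with $\tr$ and with $\Ad_j$ for $j<n$. The {\bf slit matrix} of $\bu=(u_1,\dots,u_n)$ is
\[
\omega_M(\bu)=\frac{\ell\,\Ts_{u_n}\cdots\Ts_{u_1}\Psi}{\Lambda_M(u_1)\cdots\Lambda_M(u_n)}.
\]
In a list of arguments, $u^{k}$ stands for $k$ copies of $u$.

For real angles in $(0,\pi)$, the entry $\omega_M(\bu)(\ba,\bb)$ is the normalized partition function of the cylinder, cut along the path with steps $e^{iu_1},\dots,e^{iu_n}$. The right side of the cut carries the spins $\ba$, and the left side carries $\bb$. Each copy of an inner vertex of the cut has weight $\sqrt\nu$. In particular, the diagonal of $\omega_M(\bu)$ is the law of the spins along the path. Reflecting the picture in a vertical or a horizontal line, and continuing analytically, we obtain
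\begin{equation}\label{eq:sym}
\omega_M(\pi-u_1,\dots,\pi-u_n)=\omega_M(\bu)^t,\qquad\omega_M(\pi-u_n,\dots,\pi-u_1)=\mathsf J\,\omega_M(\bu)\,\mathsf J,
\end{equation}
where $\mathsf J$ reverses paths.

Since $\Ts_0=\iota$, the same description holds when the first $k<M$ angles are $0$. The cut then begins with $k$ horizontal edges, which carry $\ba$ below and $\bb$ above. By (\ref{eq:sym}), it also holds when the last $k$ angles are $\pi$. For instance, for $k<M$,
\begin{equation}\label{eq:zero}
\omega_M(0^k)(\ba,\bb)=\sum_{\mathbf c}\Psi(\ba\mathbf c)\Psi(\bb\mathbf c),
\end{equation}
where $\mathbf c$ runs over the paths of length $M-k$ which close up $\ba$.

By (\ref{eq:norm}) and Proposition \ref{prop:eigen}, there is a constant $K$ with the following property. For every compact subset of $\overline\Sigma$ and all large enough $M$, we have
\begin{equation}\label{eq:K}
\|\Ts_u\|\le K|\Lambda_M(u)|,\qquad\|\omega_M(u_1,\dots,u_n)\|_1\le K^{n+1},
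\end{equation}
for all $n$ and all arguments in that subset. The second bound follows from the first and from $\|\Psi\|_1\le|S|$.

We now pass to a further subsequence, along which $\omega_M$ converges locally uniformly on every $\Sigma^n$. Call the limit $\omega$.

\begin{prop}\label{prop:rot}
We have $\omega(u_1+s,\dots,u_n+s)=\omega(u_1,\dots,u_n)$ whenever all arguments are in $\Sigma$. Moreover, for $\alpha_1,\dots,\alpha_n\in(0,\pi)$ and $0<s<\pi-\max_j\alpha_j$,
\begin{equation}\label{eq:bdry}
\lim_{M}\omega_M(0^m,\alpha_1,\dots,\alpha_n)=\omega(s^m,\alpha_1+s,\dots,\alpha_n+s).
\end{equation}
\end{prop}

\begin{proof}
Let $u_0\in i\RR$ and $|u-u_0|\le\eps_1=\min\{\eps,1/(2C_0K)\}$. Apply $\ell$ to (\ref{eq:key}) with $\xi=\Psi$, and then move the argument $u$ by Lemma \ref{lem:exchange}. For large $M$, every $k\ge0$ and every list $\bv$ at which $\Lambda_M$ does not vanish, we get
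\begin{equation}\label{eq:exp}
\omega_M(u_0^k,u,\bv)=\Ad_k(u_0-u)\cdots\Ad_1(u_0-u)\sum_{l\ge0}\Delta^l\,\omega_M(u_0^{k+l+1},\bv).
\end{equation}

\medskip\noindent{\em Step 1: Hermitian boundary values.} Call a list $\bv$ of imaginary numbers {\em good} if $\omega_M(\bv)-\omega_M(\bv)^*\to0$. If $u$ is imaginary, $X(u_0-u)$ is a multiple of a unitary operator. The maps $\Ad_j(u_0-u)$ and $\Delta$ then commute with taking adjoints. By (\ref{eq:K}), the series in (\ref{eq:exp}) converges uniformly in $M$. Therefore, if $(u_0^k,\bv)$ is good for every $k$, so is $(u_0^k,u,\bv)$.

Suppose that all the lists $u_0^k$ are good. By induction on the length, every list of imaginary numbers within distance $\eps_1$ of $u_0$ is then good. The lists $0^k$ are good by (\ref{eq:zero}). Moving along the axis by steps of size $\eps_1$, we conclude that every imaginary list of diameter at most $\eps_1$ is good.

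\medskip\noindent{\em Step 2: invariance.} Fix $t_1,\dots,t_n\in[0,\eps_1]$, and let $H_M(u)=\omega_M(u+it_1,\dots,u+it_n)$. By (\ref{eq:sym}), $H_M(\pi+it)=H_M(it)^*$ for real $t$. So $H_M-H_M^*$ tends to $0$ at every point of $\partial\Sigma$.

On a rectangle $\overline\Sigma\cap\{|\im u|\le L\}$, and for large $M$, the entries of $H_M-H_M^*$ are harmonic and bounded by $2K^{n+1}$. Represent them by harmonic measure, let $M\to\infty$, and then let $L\to\infty$. We find that $H=\lim H_M$ is Hermitian throughout $\Sigma$. Being holomorphic, it is constant.

Hence $\sum_j\partial\omega/\partial u_j$ vanishes at the points $(\pi/2+it_j)_j$ with $t_j\in[0,\eps_1]$. By the identity theorem it vanishes on $\Sigma^n$. Since $\Sigma^n$ is convex, the first claim follows.

\medskip\noindent{\em Step 3: horizontal steps.} Let $s$ be complex and small, with $C_0|s|\le2^{-m}/K$, and let $\bv=(\alpha_j+s)_j$. We claim that, for large $M$, for $0\le j\le m$ and for all $k$,
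\[
\|\omega_M(0^k,s^j,\bv)\|_1\le C_j'\,(2^jK)^k,
\]
with $C'_j$ independent of $M$, $k$ and $s$. For $j=0$, this is (\ref{eq:K}). To go from $j$ to $j+1$, use (\ref{eq:exp}) with $u_0=0$ and $u=s$. Each of the $k$ conjugations has norm at most $2$, and $\|\Delta\|\,2^jK\le1/2$, which proves the claim.

The functions $s\mapsto\omega_M(s^m,\bv)$ are thus holomorphic and uniformly bounded in a disc around $0$. They converge to a constant in its right half by Step 2. By Vitali's theorem, they converge to the same constant at $s=0$.
\end{proof}

\subsection{Proof}\label{sec:end1}

We denote also by $f$ the operator of multiplication by $f(\sigma_0)$. Let $\xi$ run over a common orthonormal basis of eigenvectors of $T_M$, with eigenvalues $\lambda_\xi$. Consider the measure which gives mass $|\langle\xi,f\Psi\rangle|^2$ to the function $\lambda_\xi e^{-M\psi}$. Its total mass is at most $1$. By (\ref{eq:norm}), it lives on the compact space of holomorphic functions $r$ on $\Sigma$ with $|r|\le C$ and $r(\pi-\bar u)=\overline{r(u)}$.

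Let $\mu_f$ be a weak subsequential limit of these measures. By Proposition \ref{prop:eigen}, its support consists of functions $r(u)=B(e^{iu})$ with $B\in\B$. For $\bu\in\Sigma^n$,
\begin{equation}\label{eq:moments}
\int\prod_{j=1}^nr(u_j)\,d\mu_f=\lim_M\,\langle f\Psi,\hT(u_n)\cdots\hT(u_1)f\Psi\rangle=\sum_{\ba}f(a_0)f(a_n)\,\omega(\bu)(\ba,\ba).
\end{equation}
These moments determine $\mu_f$, by the Stone--Weierstrass theorem. By Proposition \ref{prop:rot}, $\mu_f$ is therefore invariant under $r\mapsto r(\cdot+it)$, that is under dilations of $B$.

Let $x,y$ be vertices of $G_{\bal}$. Exchanging them if necessary, we may suppose that $y$ is not below $x$. If a shortest path has $m\ge0$ steps equal to $1$ and none equal to $-1$, take these steps first. On the cylinder, the law of the spins along the path is the diagonal of $\omega_M(0^m,\bv)$, where $\bv$ lists the angles of the rows between $x$ and $y$. Formula (\ref{eq:local}) then follows from Proposition \ref{prop:rot} and (\ref{eq:moments}), with $\zeta=e^{is}$. If the horizontal steps equal $-1$, the same argument applies after the first symmetry of (\ref{eq:sym}). This proves the first part of Theorem \ref{thm1}.

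For the second part, let $\theta=\pi-\varphi$, and suppose at first that $\varrho(\theta)\ne0$. Let $Q$ be a parallelogram of $G_\theta$ with sides $m$ and $ne^{i\theta}$. Its boundary consists of two paths from the lower left corner to the upper right one. Let $\ba$ be the spins along the bottom and right sides, and $\mathbf c$ those along the left and top sides. On a wide cylinder, the probability of a configuration of $Q$ is the product of the entries of $X(\theta)$ given by its rhombi, times a factor $O_M(\ba,\mathbf c)$ which accounts for the outside of $Q$.

Cutting along the first path, which has $Q$ on its left, we obtain
\[
\omega_M(0^m,\theta^n)=O_M\,Z_Q,
\]
where the partition function $Z_Q(\mathbf c,\bb)$ of $Q$ is a product of $mn$ operators $X_j(\theta)$. This matrix is invertible. So the slit matrix determines $O_M$, and hence the law of the spins in $Q$.

The rotation by $\varphi$ maps $G_\theta$ onto $G_\varphi$, and preserves the weights. The law of the spins in $e^{i\varphi}Q\subset G_\varphi$ is thus obtained by the same formula from $\omega_M(\varphi^m,\pi^n)$. By (\ref{eq:bdry}) and the second symmetry of (\ref{eq:sym}), both slit matrices converge to $\omega(s^m,(\theta+s)^n)$, where $0<s<\varphi$. The two limiting laws therefore agree. The zeros of $\varrho$ are isolated, and the remaining values of $\theta$ follow by continuity.\hspace*{\fill}$\square$

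\section{Proof of Theorem \ref{thm2}}

At large distance, only those $B\in\B$ for which $|B(i)|$ is close to $1$ contribute. Section \ref{sec:B} shows that, for such $B$, the product in (\ref{eq:local}) is close to an ordinary exponential of $y-x$. Section \ref{sec:end2} deduces the theorem. As in \cite{DKKMO}, rhombic lattices serve as an intermediate step between the square lattice and its rotated copy.

\subsection{Functions of the class $\B$}\label{sec:B}

Define the {\bf energy} of $B\in\B$ by $E=-\log|B(i)|\in[0,\infty]$.

\begin{lem}\label{lem:B}
Let $B\in\B$ and $|w|=1$.
\begin{enumerate}
\item If $\im w>0$, then $|B(w)|\le\exp\bigl(-\frac18\min(E,1)\im w\bigr)$.
\item If $E$ is small enough, there are real numbers $p,q=O(E)$ with $p+q=E$, and a sign, all independent of $w$, such that
\[
B(w)=\pm\exp\bigl(ipw-iq\bar w+O(E^3)\bigr)\qquad\text{for }\im w\ge0.
\]
\end{enumerate}
The constants depend only on $\eps$.
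\end{lem}

\begin{proof}
The hyperbolic distance $d$ from $i$ to $w$ satisfies $e^{-d}\ge\frac12\im w$. The Schwarz--Pick lemma gives $1-|B(w)|\ge\frac14(1-e^{-E})\im w$, which implies the first part.

A nonzero $B\in\B$ is an inner function whose singular measure is carried by $\{0,\infty\}$. Its canonical factorization is
\begin{equation}\label{eq:fact}
B(w)=\kappa\,e^{ip_0w-iq_0/w}\prod_{|a|\le1}\frac{1-a/w}{1-\bar a/w}\;\prod_{|a|>1}\frac{1-w/a}{1-w/\bar a},
\end{equation}
where $a$ runs over the zeros, $|\kappa|=1$ and $p_0,q_0\ge0$. The factor of a zero $a$ has squared modulus $1-4\im a/|i-\bar a|^2$ at $w=i$. Since $\im a\ge|a|\sin\eps$, it follows that
\[
p_0+q_0+\sum_a\min(|a|,|a|^{-1})\le\frac{2E}{\sin\eps}.
\]
When $E$ is small, we may therefore expand the logarithm of each factor on the unit circle. We get $B(w)=\kappa\exp\sum_{k\ne0}c_kw^k$, where the $c_k$ are imaginary and $|c_k|\le(CE)^{|k|}$. The symmetry $B(-\bar w)=\overline{B(w)}$ forces $\kappa=\pm1$, and $c_k=0$ for even $k$. Write $c_1=ip$ and $c_{-1}=-iq$. Evaluating at $w=i$ shows that $p+q=E+O(E^3)$, and we adjust $p$ by $O(E^3)$.
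\end{proof}

A dilation multiplies $p_0$ by $t$ and $q_0$ by $1/t$ in (\ref{eq:fact}). Since $\mu_f$ is finite and invariant, $p_0=q_0=0$ for almost every nonzero $B$. This justifies the first comment of Section \ref{sec:results}.

\subsection{Proof}\label{sec:end2}

{\em Two-point function.} Every step of a shortest path from $0$ to $x$ in $\ZZ^2$ makes an acute angle with $x$. We may thus take $\zeta=i\bar x/R$ in (\ref{eq:local}), so that $\sum_j\zeta e_j=iR$. The number of steps is even, and at most $\sqrt2R$.

Let $L=\log(R/\Gamma_f(R))$. By assumption $L\le R^{2/3}$, so $E_1=16L/R$ is small when $R$ is large. If $E\le E_1$, Lemma \ref{lem:B} gives
\[
\prod_jB(\zeta e_j)=\exp\bigl(-RE+O(RE_1^3)\bigr)=e^{-RE}\bigl(1+O(L^3/R^2)\bigr).
\]
If $E>E_1$, both this product and $e^{-RE}$ have modulus at most $e^{-RE_1/8}=e^{-2L}\le\Gamma_f(R)/R^2$. Integrating with respect to $\mu_f$ proves the first part.

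\medskip\noindent{\em Higher correlations.} We first compare $\ZZ^2$ with $G_\theta$, for a fixed $\theta\in(0,\pi)$. Suppose that $\im z_1<\dots<\im z_k$. Let $x_j\in\ZZ^2$ and $v_j\in G_\theta$ have the same parity, and be at bounded distance from $Rz_j$. We claim that
\begin{equation}\label{eq:univ}
\Bigl|\,\EE\prod_jf_j(\sigma_{x_j})-\EE_\theta\prod_jf_j(\sigma_{v_j})\Bigr|\le\frac CR\prod_j\Theta_{f_j}(cR)+Ce^{-cR}.
\end{equation}

Write $v_{j+1}-v_j=m_j+n_je^{i\theta}$. The operator $\hT(0)$ is the unitary translation by one site. On the cylinder, the second expectation is therefore
\[
\langle\Psi,f_kV_{k-1}f_{k-1}\cdots V_1f_1\Psi\rangle,\qquad V_j=\hT(0)^{m_j}\hT(\theta)^{n_j}.
\]
The first one has the same form, with operators $V'_j$ built from $\hT(0)$ and $P=\hT(\pi/2)$. All these operators are contractions.

Let $n=\lfloor c_1R\rfloor$, where $c_1=\frac18\min_j\im(z_{j+1}-z_j)$, and set $F_j=P^nf_jP^n$. For $M>2n$, we have
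\begin{equation}\label{eq:F}
\|F_j\|\le\Theta_{f_j}(n).
\end{equation}
Indeed, by (\ref{eq:cyl}), $\langle h\Psi,F_j\,h'\Psi\rangle$ is the expectation of $\bar h\,f_j(\sigma_0)\,h'$, where $h$ and $h'$ are evaluated on the lines of heights $n$ and $-n$. Conditioning on the spins outside the interior of the box $[-n,n]^2$, and using the Cauchy--Schwarz inequality, bounds it by $\Theta_{f_j}(n)\|h\Psi\|\|h'\Psi\|$.

Fix a small $E_0>0$, independent of $R$ and $M$. Let $\Pi$ be the projection onto the eigenvectors of $P$ whose eigenvalue has modulus at least $e^{-E_0}$. Set $Y_j=V_jP^{-2n}\Pi$ and $Y'_j=V'_jP^{-2n}\Pi$. These operators are diagonal in the common basis of eigenvectors. By Proposition \ref{prop:eigen}, the upper limits of their norms as $M\to\infty$ can be estimated by replacing $\hT(u)$ with $B(e^{iu})$, for $B\in\B$.

For $E\ge E_0$, the first part of Lemma \ref{lem:B} gives
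\[
\limsup_M\|V_j-P^nY_jP^n\|\le e^{-cR},
\]
and the same holds for $V'_j$. For $E\le E_0$, its second part shows that the limiting eigenvalue of $Y_j$ is
\[
(\pm1)^{m_j+n_j}\exp\bigl(ipz-iq\bar z+2nE+O(RE^3)\bigr),\qquad z=v_{j+1}-v_j.
\]
That of $Y'_j$ has the same sign and the same form, with $z$ changed by $O(1)$. Since $\re(ipz-iq\bar z)=-E\im z$, both exponents have real part at most $-cRE$, provided that $E_0$ is small and $R$ is large. Hence $\limsup_M\|Y_j\|\le1$, $\limsup_M\|Y'_j\|\le1$, and
\[
\limsup_M\|Y_j-Y'_j\|\le C\sup_{E\ge0}\,(E+RE^3)e^{-cRE}\le\frac{C'}R.
\]
Up to errors $O(e^{-cR})$, the two expectations are the limits of $\langle\Psi,F_kY_{k-1}F_{k-1}\cdots Y_1F_1\Psi\rangle$ and of the same expression with the $Y'_j$. Replacing the $Y_j$ one at a time and using (\ref{eq:F}) proves (\ref{eq:univ}), since $\Theta_{f_j}$ is nonincreasing.

Finally, take $\theta=\pi-\varphi$, and choose the $v_j\in G_\theta$ as above. By the second part of Theorem \ref{thm1},
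\[
\EE_\theta\prod_jf_j(\sigma_{v_j})=\EE_\varphi\prod_jf_j(\sigma_{e^{i\varphi}v_j}).
\]
The vertex $e^{i\varphi}v_j$ of $G_\varphi$ has the parity of $y_j$, and is at bounded distance from $Re^{i\varphi}z_j$. Apply (\ref{eq:univ}) to the left side, and then, after reordering the points by height, to the right side. This proves the second part of Theorem \ref{thm2}.\hspace*{\fill}$\square$

\end{document}
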